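\documentclass[10pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\hb}{\mathcal{B}}
\newcommand{\ee}{\mathsf{e}}
\newcommand{\yy}{\mathbf{y}}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem*{question}{Question}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}

\title[Limit sets and orbital functions]{Limit sets and orbital functions of finitely generated Poincar\'e groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that Ahlfors' measure conjecture fails in every dimension $d \ge 4$: there are finitely generated discrete groups of isometries of $\HH^d$ whose limit sets are nowhere dense and have positive Lebesgue measure. Their critical exponents can be taken arbitrarily close to $2$.
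\end{abstract}

\maketitle

\section{Introduction}

Let $\HH^d$ be the real hyperbolic space of dimension $d \ge 2$ and let $\partial \HH^d$ be its sphere at infinity. We keep the vocabulary of \cite{Bo2}: a Poincar\'e group is a torsion free discrete group $\Gamma$ of orientation preserving isometries of $\HH^d$, and it is Kleinian when $d=3$. We write $M_\Gamma$ for the quotient manifold and $p_\Gamma$ for its heat kernel. The size of an orbit can be measured in two ways. One may look at the \textbf{limit set} $\Lambda_\Gamma \subset \partial \HH^d$ on which it accumulates. One may also count its points, through the \textbf{orbital function} and the \textbf{critical exponent}
$$ N_\Gamma(x,y,\rho) := \sharp \{ \gamma \in \Gamma \ , \ d(x,\gamma y) \le \rho \} \ , \qquad \delta_\Gamma := \limsup_{\rho \to \infty} \frac{\ln N_\Gamma(x,y,\rho)}{\rho} \ . $$

In the sixties Ahlfors \cite{Ah1} conjectured that the limit set of a finitely generated Kleinian group either is the whole sphere or has measure zero. He proved it for geometrically finite groups \cite{Ah2}, and Abikoff \cite{Ab} showed that finite generation cannot be dropped. Sullivan \cite{Su1} proved that the limit set of a finitely generated Kleinian group contains no wandering set of positive area. Canary \cite{Ca}, following Thurston and Bonahon, deduced the conjecture from tameness, which was then established by Agol \cite{Ag1} and by Calegari and Gabai \cite{CG}. Together with the work of Bishop and Jones \cite{BJ}, this shows that the two measurements agree: for a non-elementary finitely generated Kleinian group, $\delta_\Gamma$ is the Hausdorff dimension of $\Lambda_\Gamma$. Boulanger \cite{Bo1,Bo2} went beyond the exponent. He compared orbital functions with heat kernels, found the order of growth of $N_\Gamma$ for degenerate groups of positive injectivity radius, and pointed to the general finitely generated Poincar\'e group as the object to understand. \\

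Much less is known when $d \ge 4$. Geometrically finite groups still satisfy Ahlfors' alternative, and their exponent is still the dimension of their limit set \cite{Su2,Tu}. Finitely generated groups of small exponent are geometrically finite, by work of Liu and Wang \cite{LW1,LW2}. In the other direction, Kapovich and Potyagailo \cite{KP} showed that Ahlfors' \emph{finiteness} theorem fails in $\HH^4$, and further wild groups were found in \cite{BM,Ka1,IMM}. These examples come from normal subgroups of geometrically finite groups. Such a subgroup has the same limit set as the ambient group, so it cannot violate the measure conjecture. To our knowledge, both this conjecture and the equality between exponent and dimension have remained open in every dimension $d \ge 4$. We refer to \cite{Ka2} for a survey of this circle of questions. \\

This article shows that both statements are false. In fact, the limit set of a finitely generated group can be made to contain any given Cantor set while its orbital function stays small.

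\begin{theorem}[main theorem]
\label{maintheo}
Let $d \ge 4$ and $\epsilon > 0$. Let $K \subset \partial \HH^d$ be a non-empty compact set with empty interior and connected complement. There is a finitely generated Poincar\'e group $\Gamma$ acting on $\HH^d$ such that
\begin{enumerate}
\item $K \subset \Lambda_\Gamma$ and $\Lambda_\Gamma \neq \partial \HH^d$;
\item $\gamma K \cap K = \emptyset$ for every $\gamma \in \Gamma \setminus \{1\}$;
\item $2 \le \delta_\Gamma \le 2 + \epsilon$.
\end{enumerate}
The group $\Gamma$ is a free product of finitely many closed surface groups and a copy of $\ZZ$.
\end{theorem}

In particular $\Gamma$ is finitely presented, and even word hyperbolic.

\begin{corollary}
\label{maincor}
For every $d \ge 4$ there is a finitely presented Poincar\'e group $\Gamma$ acting on $\HH^d$ with the following properties.
\begin{itemize}
\item Its limit set is nowhere dense and has positive Lebesgue measure. It even contains a wandering set of positive measure.
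\item Its critical exponent is smaller than the Hausdorff dimension of its limit set.
\item The heat kernel $p_\Gamma(x,x,t)$ decays exponentially in $t$, and yet there are points from which Brownian motion stays in the convex core of $M_\Gamma$ forever with positive probability.
\end{itemize}
\end{corollary}

To deduce the corollary, take $\epsilon < 1$ and let $K \subset \RR^{d-1}$ be a product of Cantor sets of positive length. A limit set which is not the whole sphere is nowhere dense, and $\delta_\Gamma < d-1$, so the first two items hold. The bound $\delta_\Gamma < d-1$ also makes the bottom of the spectrum of $M_\Gamma$ positive \cite{Su3}, whence the decay of $p_\Gamma$. Finally, the harmonic measure of $\Lambda_\Gamma$ is a harmonic function with values in $[0,1]$. It is at most $1/2$ outside the convex hull of $\Lambda_\Gamma$, and it exceeds $1/2$ somewhere by the Lebesgue density theorem. The last claim follows by optional stopping. \\

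The corollary is a counterpart, for groups, of the Julia sets of positive area of Buff and Ch\'eritat \cite{BC}, but the method is unrelated. The idea of using the fibre of a hyperbolic $3$-manifold as a source of wild finitely generated groups is that of \cite{KP}. We also use the classical bending construction \cite{JM}, Agol's theorems on virtual fibring and separability \cite{Ag2}, and mixing as a supply of geodesic segments, in the spirit of \cite{KM}. Our combination argument rests on a projection inequality of the kind used in \cite{Be,BBF}. What is new is the way the fibre groups are glued. We glue them along \emph{non-periodic} geodesics, and the itineraries of these geodesics store an infinite sequence of instructions in finitely many matrices. An overview is given in Section \ref{secoverview}. \\

A finitely generated Kleinian group whose limit set is the whole sphere acts ergodically on it \cite{Ca}. Our groups always have a domain of discontinuity, so they say nothing about the following.

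\begin{question}
Let $d \ge 4$ and let $\Gamma$ be a finitely generated Poincar\'e group with $\Lambda_\Gamma = \partial \HH^d$. Must $\Gamma$ act ergodically on $\partial \HH^d$?
\end{question}

\textbf{About the notation.} From now on $d$, $\epsilon$ and $K$ are fixed. We use the upper half-space model, with $\partial \HH^d = \RR^{d-1} \cup \{\infty\}$ and $\infty \notin K$. We write $B(x,\rho)$ for a closed hyperbolic ball and $\hb(z,r)$ for the closed Euclidean half-ball of centre $z \in \RR^{d-1}$ and radius $r$, which is a hyperbolic half-space. The group of orientation preserving isometries of $\HH^d$ is $G$, and $\dist$ is a left invariant Riemannian distance on $G$. Projections on closed convex sets are nearest point projections.

\section{First definitions and overview of the argument}
\label{secoverview}

A \textbf{wedge} is the intersection of two closed half-spaces of a totally geodesic copy of $\HH^4$ in $\HH^d$, with dihedral angle $\pi/4$. The plane along which its two faces meet is its \textbf{ridge}. We fix a wedge $W$, with ridge $Q$, and a unit vector tangent to $Q$. This vector has a base point $o$ and generates a line $L$. All such data are congruent under $G$, and we shall make a convenient choice in Lemma \ref{lemperiodic}.

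Let $S \simeq \mathrm{PSL}_2(\RR)$ be the subgroup of $G$ which preserves the oriented plane $Q$ and acts trivially on its orthogonal complement in the hyperboloid model. It preserves $W$. We identify $S$ with $T^1Q$, so that the geodesic flow is right multiplication by the translations $a_t \in S$ along $L$. A \textbf{hinge} is an element of $G$ which fixes $L$ pointwise. Hinges commute with every $a_t$.

\begin{definition}
\label{defnecklace}
Let $(\sigma_k)_{k \in \ZZ}$ be a $q$-periodic sequence of hinges. A \textbf{necklace} is a sequence $(\Phi_k)_{k \in \ZZ}$ in $G$ such that
$$ \Phi_{k+1} = \Phi_k \, u_k \, \sigma_k \quad \text{with} \quad u_k \in S \ . $$
The $u_k$ are its \textbf{controls} and the wedges $W_k := \Phi_k W$ are its \textbf{beads}. We set $L_k := \Phi_k L$ and $p_k := \Phi_k o$. The ridge of $W_k$ contains both $L_k$ and $L_{k+1}$.

The necklace is \textbf{$D$-spread along $K$} if there are half-balls $E_k \supset W_k$ such that the following holds for every $k$.
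\begin{itemize}
\item[(N1)] For every $y \in \HH^d$, at least one of the projections of $y$ on $W_{k-1}$ and on $W_k$ is within $D$ of $L_k$. The projection of either of these beads on the other is within $D$ of $L_k$.
\item[(N2)] We have $d(p_k,L_{k+1}) \le D$. The projection on $W_k$ of any point outside $E_k$ is within $D$ of $p_k$ and of $L_{k+1}$.
\item[(N3)] If $|k-l| \ge 2$, then $E_k \cap E_l = \emptyset$, and for $x \in E_k$ and $y \in E_l$ we have $d(x,y) \ge d(p_k,p_l) + d(p_l,y) - D$.
\item[(N4)] $\sum_{l} e^{-2 d(p_k,p_l)} \le D$.
\item[(N5)] The union of the $E_l$ is bounded in $\RR^d$, their closures miss $K$, and their radii tend to $0$ as $|l| \to \infty$. Every point of $K$ is an accumulation point of $(p_l)$.
\end{itemize}
\end{definition}

We want a finitely generated group whose limit set visits every bead of such a necklace. Each bead will contain the limit set of a surface group. These surface groups come from the following application of bending, which is proved in the appendix.

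\begin{proposition}[folded fibre groups]
\label{propfold}
There is $C_0 = C_0(\epsilon)$ such that for every $R > 0$ one can find a discrete subgroup $H < G$ isomorphic to the fundamental group of a closed hyperbolic $3$-manifold, a homomorphism $\chi : H \to \ZZ$, an $H$-invariant closed convex set $Y$ and an $H$-invariant measure $\mu$ on $Y$ such that
\begin{itemize}
\item[(F1)] $\ker \chi$ is a closed surface group of critical exponent at least $2$;
\item[(F2)] $H \cap S$ is a cocompact lattice in $S$ on which $\chi$ is non-zero;
\item[(F3)] $Y \subset W$, and $Y$ contains every point of $W$ within $R$ of $Q$;
\item[(F4)] $\mu(B(x,1)) \ge 1$ and $\mu(B(x,\rho)) \le C_0 \, e^{(2 + \epsilon/2)\rho}$ for all $x \in H \cdot Q$, $\rho \ge 0$.
\end{itemize}
\end{proposition}

The next proposition is the heart of the matter. It says that the infinitely many controls of a suitable necklace can be read off from $2q$ lines.

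\begin{proposition}[encoding proposition]
\label{propencoding}
There are a $q$-periodic sequence of hinges $(\sigma_k)$ and $D > 0$ with the following property. For every $R > 0$, and $H, \chi$ as in Proposition \ref{propfold}, there are a necklace which is $D$-spread along $K$, a finite index subgroup $\Gamma_0 < \ker \chi$, a number $T > 0$ and elements $f_k^\pm \in S$, $b_k \in \Gamma_0 \cap S$ such that
\begin{itemize}
\item[(E1)] for every $k \in \ZZ$, the control of the necklace is $u_k = (f_k^-)^{-1} \, b_k \, f_k^+$, and $f_{k+q}^\pm = f_k^\pm a_T$;
\item[(E2)] for every $i$, a ball of radius $R$ meets at most two members of the family of lines $b f_i^\pm L$, indexed by $(b,\pm) \in \Gamma_0 \times \{-,+\}$. If it meets two, their indices are $(b,-)$ and $(b b_k,+)$ for some $b \in \Gamma_0$ and some $k \equiv i \bmod q$;
\item[(E3)] $b_k \ne b_l$ whenever $k \equiv l \bmod q$ and $k \neq l$.
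\end{itemize}
\end{proposition}

Let us explain why this gives a finitely generated group. Set
\begin{equation}
\label{eqdefg}
g_k := f_k^+ \, \sigma_k \, (f_{k+1}^-)^{-1} \ , \qquad \Xi_k := \Phi_k \, (f_k^-)^{-1} \ .
\end{equation}
Since hinges commute with $a_T$, property (E1) gives
\begin{equation}
\label{eqkey}
g_{k+q} = g_k \ , \qquad \Xi_{k+1} = \Xi_k \, b_k \, g_k \ , \qquad \Xi_k W = W_k \ .
\end{equation}
So we pass from each bead to the next using only the surface group $\Gamma_0$ and the $q$ isometries $g_0, \dots, g_{q-1}$.

The picture behind (E2) is as follows. The group $\Gamma_0$ uniformises an infinite cyclic cover of a closed $3$-manifold. For each $i$, the two lines $f_i^\pm L$ run through this cover from one end to the other. They stay far apart, except that they meet once in each period, and their relative position at a meeting is a control of the necklace. Since the geodesic flow is mixing, each meeting can be prescribed up to a small error, and each error can be corrected in the following period. Since the cover is infinite, the lines never return to a place they have already used. This is what keeps the group discrete.

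Section \ref{secnecklaces} builds spread necklaces. Section \ref{secproof} deduces the main theorem from the two propositions above; discreteness comes out of an estimate on the orbital function. Section \ref{secencoding} proves the encoding proposition. \\

We shall use two standard facts of hyperbolic geometry. If $Y$ is closed and convex, $x \in Y$ and $y'$ is the projection of $y$ on $Y$, then
\begin{equation}
\label{eqpyth}
d(x,y) \ge d(x,y') + d(y',y) - 2 \ .
\end{equation}
The other fact is the local to global principle for broken geodesics.

\begin{lemma}
\label{lembroken}
For every $\theta > 0$ there is $c > 0$ with the following property. Consider a broken geodesic with $j$ corners, all of angle at least $\theta$, whose sides other than the first and the last have length at least $c$. Then the distance between its endpoints is at least its length minus $cj$.
\end{lemma}

\section{Necklaces}
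\label{secnecklaces}

\subsection{A periodic necklace}

Let $q := d(d-1)$, an even number. Let $e_1, \dots, e_{d-1}$ be the standard basis of $\RR^{d-1}$, let $\tau \in G$ be the translation by $q e_1$, and set $c_k := (k + \frac12) e_1$.

\begin{lemma}
\label{lemperiodic}
For a suitable choice of $W$ and of its reference vector, there are a $q$-periodic sequence of hinges $(\sigma_k)$ and a necklace $(\Theta_k)$, with $q$-periodic controls $(\bar u_k)$, such that $\Theta_0 = 1$, $\Theta_{k+q} = \tau \Theta_k$ and
\begin{enumerate}
\item the ideal boundaries of $\Theta_{k-1} W$ and $\Theta_k W$ meet only at the endpoints of $\Theta_k L$;
\item $\Theta_k W \subset \hb(c_k, 3/4)$;
\item the map $S^q \to G$, $(u_0, \dots, u_{q-1}) \mapsto u_0 \sigma_0 \cdots u_{q-1} \sigma_{q-1}$, is a submersion at $(\bar u_0, \dots, \bar u_{q-1})$, where its value is $\tau$.
\end{enumerate}
\end{lemma}

\textbf{Proof.} We start from an explicit chain in $\RR^3 \subset \RR^{d-1}$. Consider the lenses
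$$ \Delta_k := \left\{ x \in \RR^3 \ , \ \tfrac12 - (-1)^k \sqrt{2} \, x_3 \le |x - c_k|^2 \le \tfrac12 \right\} \ . $$
The two spheres bounding $\Delta_k$ meet at angle $\pi/4$ along the circle of centre $c_k$ and radius $1/\sqrt2$ in the plane $\{x_3 = 0\}$. So $\Delta_k$ is the ideal boundary of a wedge $V_k \subset \hb(c_k, 1/\sqrt2)$, whose ridge is bounded by this circle. Apart from the circle, $\Delta_k$ lies in $\{(-1)^k x_3 > 0\}$. Hence $\Delta_{k-1} \cap \Delta_k$ consists of the two points $k e_1 \pm \frac12 e_2$. The line $\ell_k$ joining them lies in both ridges and is orthogonal to the hyperplane $P := \{x_2 = 0\}$, at a point $\omega_k$.

We now move the points $\omega_k$ slightly inside $P$, keeping $\omega_{k+q} = \tau \omega_k$. Let $\ell_k$ be the line orthogonal to $P$ at the new $\omega_k$. The lines $\ell_k$ and $\ell_{k+1}$ still lie in a common plane. We move $V_k$ by an isometry close to the identity so that this plane is its ridge, keeping $V_{k+q} = \tau V_k$. Then $V_k \subset \hb(c_k,3/4)$. The ideal boundaries of $V_{k-1}$ and $V_k$ still meet only at the endpoints of $\ell_k$. Indeed, both wedges are invariant under the translations along $\ell_k$, and the quotient by these translations of the sphere minus the two endpoints is compact, so the condition is open.

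In the hyperboloid model, write $P = \mathbf v^\perp$ and identify the Lie algebra of $G$ with $\bigwedge^2 \RR^{d,1}$. The conjugate of $S$ attached to the ridge of $V_k$ has Lie algebra spanned by
$$ \mathbf v \wedge \omega_k \ , \quad \mathbf v \wedge \omega_{k+1} \ , \quad \omega_k \wedge \omega_{k+1} \ . $$
Consider the tuples $(\omega_0, \dots, \omega_{q-1}) \in P^q$ for which these bivectors, for $0 \le k \le q-2$, span $\bigwedge^2 \RR^{d,1}$. There is such a tuple: take a basis of $\mathbf v^\perp$ made of $d$ points of $P$ and list its $q/2$ pairs one after the other. By analyticity these tuples are dense, and we choose our perturbation among them.

Take $W := V_0$, with the unit vector tangent to $\ell_0$ at $\omega_0$. Orient the $\ell_k$ periodically. Choose $\Theta_k \in G$, with $\Theta_0 = 1$ and $\Theta_{k+q} = \tau\Theta_k$, sending $W$ to $V_k$ and the reference vector to the unit vector of $\ell_k$ at $\omega_k$. Let $\bar u_k \in S$ be such that $\Theta_k \bar u_k$ and $\Theta_{k+1}$ agree on the reference vector. Then $\sigma_k := (\Theta_k \bar u_k)^{-1} \Theta_{k+1}$ is a hinge. Finally, if $u_k = h_k \bar u_k$ with $h_k \in S$, then
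$$ u_0 \sigma_0 \cdots u_{q-1} \sigma_{q-1} = (\Theta_0 h_0 \Theta_0^{-1}) \cdots (\Theta_{q-1} h_{q-1} \Theta_{q-1}^{-1}) \, \tau \ , $$
so the third item follows from the spanning property. \hfill $\blacksquare$ \\

These hinges are fixed for the rest of the article.

\subsection{Guiding a necklace towards $K$}

\begin{lemma}
\label{lemguide}
For every $\zeta > 0$ there is a sequence $(\Psi_m)_{m \in \ZZ}$ of Euclidean similarities in $G$, which we call a \textbf{$\zeta$-guide}, such that, writing $\Psi_m \hb(0,2q) = \hb(z_m, 2r_m)$,
\begin{enumerate}
\item $\dist(\Psi_m^{-1} \Psi_{m+1}, \tau) \le \zeta$;
\item $\hb(z_m,2r_m)$ and $\hb(z_n,2r_n)$ are disjoint if $|m-n| \ge 10$;
\item $\sup_m \sum_n e^{-2 d(\Psi_m o, \Psi_n o)} < \infty$;
\item the $z_m$ are bounded and accumulate at every point of $K$, the distance from $z_m$ to $K$ is at least $3r_m$, and $r_m \to 0$ as $|m| \to \infty$.
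\end{enumerate}
\end{lemma}

\textbf{Proof.} Let $U$ be the complement of $K$ in a large open ball of $\RR^{d-1}$. It is connected and its closure contains $K$. Removing the cut locus of a point for some complete metric on $U$, we get a dense open subset $U' \subset U$ diffeomorphic to $\RR^{d-1}$. Choose a sequence in $U'$ whose set of accumulation points is $K$. In the coordinates $U' \simeq \RR^{d-1}$ it tends to infinity, and we may assume that its points have distinct non-zero norms. So it lies on a properly embedded curve $t \mapsto t \, \vartheta(|t|)$, where $\vartheta$ is smooth, takes values in the unit sphere and is constant near $0$. Letting $\vartheta$ oscillate if needed, we make both halves of this curve have infinite length in $U$.

We have obtained a smooth unit speed embedding $z : \RR \to U$ which accumulates at every point of $K$. Being an embedding, it admits a continuous function $\lambda : \RR \to (0,1]$ such that
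\begin{equation}
\label{eqclear}
|z(t) - z(t')| \ge \tfrac12 \min \big( |t-t'|, \lambda(t) \big) \quad \text{for all } t, t' \ .
\end{equation}
Choose a continuous path $O(t) \in \mathrm{SO}(d-1)$ with $O(t) e_1 = z'(t)$. Let $r$ be a positive even function on $\RR$, non-increasing in $|t|$, with a small Lipschitz constant. We ask that $r(t)$ be smaller than $\lambda(t)^2 e^{-|t|}/9$ and than a third of the distance from $z(t)$ to $K$. Define $(t_m)_{m \in \ZZ}$ by $t_0 = 0$ and $t_{m+1} = t_m + r(t_m)$, so that $t_m \to \pm \infty$ as $m \to \pm \infty$. Set
$$ z_m := z(t_m) \ , \qquad r_m := r(t_m) \ , \qquad \Psi_m(x) := z_m + \frac{r_m}{q} \, O(t_m) \, x \ . $$
Item (4) is clear. Item (1) holds if the Lipschitz constant of $r$ is small and $r$ lies below a suitable positive continuous function, which we may require.

If $|m-n| \ge 10$, then $|t_m - t_n| \ge 9 \max(r_m,r_n)$, because consecutive radii are nearly equal. Item (2) then follows from \eqref{eqclear}.

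For $m \ne n$ we have $|t_m - t_n| \ge \frac12 \max(r_m,r_n)$. Since $r$ is non-increasing in $|t|$, we also have $|t_m - t_n| \ge |m-n| \min(r_m,r_n)$. The point $\Psi_m o$ is at bounded distance from the point of height $r_m$ above $z_m$. Using \eqref{eqclear} in both orders, we get
$$ e^{-d(\Psi_m o, \Psi_n o)} \le C \, \frac{r_m r_n}{|z_m - z_n|^2} \le C' \max \left( \frac{1}{|m-n|} \, , \, \frac{r_n}{\lambda(t_n)} \right) \ . $$
As $\sum_n r_n^2/\lambda(t_n)^2 \le \sum_n r_n e^{-|t_n|} < \infty$, item (3) follows. \hfill $\blacksquare$

\begin{lemma}
\label{lemspread}
There is $\kappa > 0$ such that for every guide $(\Psi_m)$ there is $D > 0$ with the following property. Any necklace such that $\dist(u_k, \bar u_k) \le \kappa$ and $\dist(\Phi_{mq}, \Psi_m) \le \kappa$, for all $k$ and $m$, is $D$-spread along $K$.
\end{lemma}

\textbf{Proof.} Set
$$ E_k := \Phi_k \Theta_k^{-1} \hb(c_k, 0.8) \ , \qquad E_k^+ := \Phi_k \Theta_k^{-1} \hb(c_k, 0.9) \ . $$
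The half-balls $\hb(c_k,0.9)$ and $\hb(c_l,0.9)$ have disjoint closures when $|k-l| \ge 2$. So, if $\kappa$ is small, $E_k^+$ and $E_l^+$ are disjoint when $2 \le |k-l| \le 10q$. If $\kappa$ is small we also have $E_k^+ \subset \hb(z_m,2r_m)$ for $mq \le k < (m+1)q$, and $p_k$ is then at bounded distance from $\Psi_m o$. By Lemma \ref{lemguide}, $E_k^+$ and $E_l^+$ are disjoint whenever $|k-l| \ge 2$, and (N4) and (N5) hold.

Up to isometry, there are only $q$ configurations $(W_k, E_k, E_k^+, p_k)$, and only $q$ configurations $(W_{k-1},W_k,L_k)$. They are those of the periodic necklace. Recall that the projection on a closed convex set extends continuously to $\overline{\HH^d}$, and sends every point outside the ideal boundary of the set into $\HH^d$.

The closure of the complement of $E_k$ is compact and misses the ideal boundary of $W_k$, so its projection is bounded. Since $u_k$ stays in a compact set, this gives (N2).

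For (N1), consider the distances from $L_k$ to the projections of $y$ on $W_{k-1}$ and on $W_k$. They are continuous functions of $y \in \overline{\HH^d} \setminus \partial L_k$ with values in $[0,\infty]$. They are invariant under the translations along $L_k$, which act cocompactly on this set. By Lemma \ref{lemperiodic} (1), their minimum is finite everywhere, and each of them is finite on the closure of the other bead. Both claims of (N1) follow by compactness.

Finally, a geodesic segment from $E_k$ to the complement of $E_k^+$ contains a point of $E_k^+$ at bounded distance from $p_k$. If $x \in E_k$, $y \in E_l$ and $|k-l| \ge 2$, then $E_k^+$ and $E_l^+$ cut out disjoint initial and final pieces of $[x,y]$. So this segment passes near $p_k$ and then near $p_l$, which gives (N3). \hfill $\blacksquare$

\section{Proof of Theorem \ref{maintheo}: reduction to the encoding proposition}
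\label{secproof}

Let $D$ be given by the encoding proposition. In this section $C$ denotes constants which depend only on $D$ and $\epsilon$. We take $R > 2D+2$, to be fixed at the end of the proof of Lemma \ref{lemcount}, and we apply Propositions \ref{propfold} and \ref{propencoding}. We use the notation \eqref{eqdefg}.

\subsection{The group and its tree}

Let $\Gamma$ be the fundamental group of a cycle of $q$ vertices, with vertex groups $\Gamma_0$ and trivial edge groups. It is the free product of $q$ copies of $\Gamma_0$ and of $\ZZ$, so it is torsion free. We map it to $G$ as follows. Put $h_0 := \Xi_0$ and $h_{i+1} := h_i g_i$. Send the $i$-th copy of $\Gamma_0$ to $h_i \Gamma_0 h_i^{-1}$, for $0 \le i < q$, and the generator of $\ZZ$ to $h_q h_0^{-1}$. We shall see that this action on $\HH^d$ is faithful and discrete.

Every vertex $v$ of the Bass--Serre tree of $\Gamma$ has a type $i \in \ZZ/q\ZZ$ and carries a coset $h \Gamma_0 \subset G$, equivariantly. Once the representative $h$ is chosen, the edges at $v$ are indexed by $\Gamma_0 \times \{-,+\}$.
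\begin{itemize}
\item The edge $(b,+)$ leads to a vertex of type $i+1$ with representative $h b g_i$, at which it has index $(1,-)$.
\item The edge $(b,-)$ leads to a vertex of type $i-1$ with representative $h b g_{i-1}^{-1}$, at which it has index $(1,+)$.
\end{itemize}
The stabiliser of $v$ is mapped isomorphically onto $h \Gamma_0 h^{-1}$ and acts on the indices by left multiplication.

We attach to $v$ the convex set $Y_v := hY$, the projection $\pi_v$ on $Y_v$, and the measure $\mu_v := h_* \mu$. We attach to the edge $\ee$ of index $(b,\pm)$ the line $L_\ee := h b f_i^\pm L$. This line does not depend on the end from which we look at $\ee$, since $g_i f_{i+1}^- L = f_i^+ L$.

By \eqref{eqkey}, the tree contains a line $(\nu_k)_{k \in \ZZ}$, the \textbf{spine}, where $\nu_k$ has type $k$ and representative $\Xi_k$. The two edges of the spine at $\nu_k$ have indices $(1,-)$ and $(b_k,+)$, and their lines are $L_k$ and $L_{k+1}$. Every edge is a translate of an edge of the spine, and (E2) reads as follows.

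\begin{itemize}
\item[($*$)] A ball of radius $R$ meets the lines of at most two edges at a given vertex. If it meets two, these edges are consecutive in a translate of the spine.
\end{itemize}

In particular, by (N2), the line of any other edge at $\nu_k$ is at distance more than $R$ from $p_k$.

By (F3), we have $Y_{\nu_k} \subset W_k$. Moreover, if the projection of a point on $W_k$ is within $D$ of the ridge, then it belongs to $Y_{\nu_k}$ and so equals the projection on $Y_{\nu_k}$. Therefore \emph{properties} (N1) \emph{and} (N2) \emph{remain true with $Y_{\nu_k}$ in place of $W_k$.}

We say that a vertex $v$ is \textbf{beyond} an edge $\ee$ leaving $v_0$ if the path from $v_0$ to $v$ starts with $\ee$. We say that $v$ \textbf{hangs from} $\nu_k$ if $\nu_k$ is the vertex of the spine closest to $v$.

\begin{lemma}
\label{lemproj}
\begin{enumerate}
\item If $v$ is beyond the edge $\ee$ leaving $v_0$, then $\pi_{v_0}(Y_v)$ is within $D$ of $L_\ee$.
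\item If $v$ hangs from $\nu_k$, then $Y_v \subset E_k$.
\end{enumerate}
\end{lemma}

\textbf{Proof.} We argue by induction on the distance $n$ in the tree from $v$ to $v_0$, respectively to $\nu_k$. Let $y \in Y_v$. The second item is clear for $n=0$. For $n \ge 1$ it follows from the first item with the same $n$. Indeed $\pi_{\nu_k}(y)$ is then within $D$ of a line at distance more than $R > 2D$ from $p_k$, so $y \in E_k$ by (N2).

For $n=1$ the first item is part of (N1). Let $n \ge 2$, and let $\ee = (v_0,v_1)$ and $\ee' = (v_1,v_2)$ be the first two edges of the path to $v$. By induction $\pi_{v_1}(y)$ is within $D$ of $L_{\ee'}$. If it is not within $D$ of $L_\ee$, then $\pi_{v_0}(y)$ is within $D$ of $L_\ee$ by (N1), and we are done. Otherwise ($*$) applies, and after a translation we may assume that $\ee$ and $\ee'$ belong to the spine. Then $v_0 = \nu_k$, and $v$ hangs from some $\nu_l$ with $|k-l| \ge 2$. By induction $y \in E_l$, so $y \notin E_k$ by (N3). By (N2), $\pi_{v_0}(y)$ is within $D$ of both $L_k$ and $L_{k+1}$, one of which is $L_\ee$. \hfill $\blacksquare$

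\subsection{Counting orbit points}

\begin{lemma}
\label{lemcount}
Let $s := 2 + \epsilon$. If $R$ is large enough, then
$$ \sum_{\gamma \in \Gamma} e^{-s \, d(p_0, \gamma p_0)} < \infty \ . $$
\end{lemma}

\textbf{Proof.} For a point $x$, a vertex $v$ and an edge $\ee$ leaving a vertex $v_0$, set
$$ I(x,v) := \int e^{-s \, d(x,y)} \, d\mu_v(y) \ , \qquad I_n(x,\ee) := \sum_v I(x,v) \ , $$
where the sum is over the vertices $v$ beyond $\ee$ at distance at most $n$ from $v_0$. Let $M_n$ be the supremum of $I_n(x,\ee)$ over all directed edges $\ee$ and all $x \in L_\ee$. We have $M_0 = 0$, and we shall show that $(M_n)$ is bounded. \\

Let $x$ be a point on the line of some edge at $v$, and set
$$ J_n(x,v) := I(x,v) + \sum_{\ee} I_n(x,\ee) \ , $$
where the sum is over the edges leaving $v$ such that $d(x,L_\ee) > R$. We claim that
\begin{equation}
\label{eqJ}
J_n(x,v) \le C \left( 1 + e^{-\epsilon R/2} M_n \right) \ .
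\end{equation}
We have $I(x,v) \le C$ by (F4). Let $y \in Y_{v'}$ with $v'$ beyond $\ee$. By Lemma \ref{lemproj} and \eqref{eqpyth}, the inequality $d(x,y) \ge d(x,z) + d(z,y) - C$ holds for all $z$ in some interval of length $1$ of $L_\ee$. Hence
$$ I_n(x,\ee) \le C \int_{L_\ee} e^{-s \, d(x,z)} I_n(z,\ee) \, dz \le C M_n \int_{L_\ee} e^{-s \, d(x,z)} \, dz \ . $$
A unit ball centred on one of the lines at $v$ has $\mu_v$-measure at least $1$. By ($*$), any unit ball contains a total length at most $4$ of these lines. So Fubini's theorem and (F4) give
$$ \sum_{\ee} \int_{L_\ee} e^{-s \, d(x,z)} \, dz \le C \int_{\{d(x,y) \ge R-1\}} e^{-s \, d(x,y)} \, d\mu_v(y) \le C e^{-\epsilon R/2} \ , $$
which proves \eqref{eqJ}. \\

Now let $\ee = (v_0,v_1)$ and $x \in L_\ee$. If no other edge at $v_1$ has its line within $R$ of $x$, then $I_{n+1}(x,\ee) \le J_n(x,v_1)$. Otherwise, by ($*$), there is exactly one such edge $\ee'$, and we may assume that $\ee$ and $\ee'$ belong to the spine, with $v_0 = \nu_k$. Then $x \in E_k$. A vertex $v$ beyond $\ee'$ hangs from some $\nu_l$ with $|k-l| \ge 2$. So $Y_v \subset E_l$, and (N3) gives
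$$ I(x,v) \le C \, e^{-s \, d(p_k,p_l)} \, I(p_l,v) \ . $$
The vertices hanging from $\nu_l$, at distance at most $n$ from it, all appear in $J_n(p_l,\nu_l)$. Thus
$$ I_{n+1}(x,\ee) \le J_n(x,v_1) + C \sum_l e^{-s \, d(p_k,p_l)} J_n(p_l,\nu_l) \ . $$
By (N4) and \eqref{eqJ}, in both cases $M_{n+1} \le C (1 + e^{-\epsilon R/2} M_n)$. This constant does not depend on $R$, and we now fix $R$ so that $C e^{-\epsilon R/2} \le 1/2$. Then $M_n \le 2C$ for all $n$. \\

The point $p_0$ lies on the line of an edge, and every vertex is on one side or the other of this edge. So $\sum_v I(p_0,v) < \infty$. For a given vertex $v$, the balls $B(\gamma p_0,1)$ with $\gamma \nu_0 = v$ have $\mu_v$-measure at least $1$. They overlap with multiplicity bounded independently of $v$, because $\Gamma_0$ is discrete. The lemma follows. \hfill $\blacksquare$

\subsection{End of the proof}

By Lemma \ref{lemcount}, the action of $\Gamma$ on $\HH^d$ is proper. Since $\Gamma$ is torsion free, the action is also faithful. So $\Gamma$ is a finitely generated Poincar\'e group, and $\delta_\Gamma \le 2 + \epsilon$. It contains a conjugate of $\Gamma_0$, so $\delta_\Gamma \ge 2$ by (F1). This is item (3) of the theorem.

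The stabiliser of $\nu_k$ has a non-empty limit set, contained in the closure of $E_k$. By (N5), the closed set $\Lambda_\Gamma$ therefore contains $K$. By Lemma \ref{lemproj}, the orbit of $p_0$ lies in the union of the $E_k$, which is bounded in $\RR^d$. So $\infty \notin \Lambda_\Gamma$. This is item (1).

Suppose that $\gamma \in \Gamma$ sends the two edges of the spine at $\nu_k$ to the two edges of the spine at $\nu_l$. Then $k \equiv l \bmod q$, and $\gamma$ acts on the indices by $(b',\pm) \mapsto (bb',\pm)$ for some $b \in \Gamma_0$. This forces $b=1$ and $b_k = b_l$, so $k=l$ by (E3). Then $\gamma$ fixes an edge and is trivial. Hence, for $\gamma \ne 1$, the spine and its image under $\gamma$ share at most one edge. All the vertices $\gamma \nu_k$ then hang from $\nu_l$ or $\nu_{l+1}$, for a single value of $l$. By Lemma \ref{lemproj}, all the points $\gamma p_k$ lie in $E_l \cup E_{l+1}$. They accumulate at every point of $\gamma K$, and the closure of $E_l \cup E_{l+1}$ misses $K$. This is item (2). \hfill $\blacksquare$

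\section{Proof of the encoding proposition}
\label{secencoding}

We first fix the constants which must not depend on $R$. We write the points of $S^{2q}$ as $\yy = (y_i^-,y_i^+)_{0 \le i < q}$, and we give $S^{2q}$ the maximum of the distances on its factors. Set $\bar \yy := (1,\bar u_i)_{0 \le i < q}$ and
$$ F(\yy) := (y_0^-)^{-1} y_0^+ \sigma_0 \ \cdots \ (y_{q-1}^-)^{-1} y_{q-1}^+ \sigma_{q-1} \ . $$
Let $\kappa$ be as in Lemma \ref{lemspread}. Choose $0 < \kappa' \le \kappa$ such that, on the closed ball $\mathcal U$ of centre $\bar \yy$ and radius $\kappa'$, each $(y_i^-)^{-1} y_i^+$ is within $\kappa$ of $\bar u_i$. By Lemma \ref{lemperiodic} (3), there is $\zeta > 0$ such that
\begin{equation}
\label{eqopen}
\dist(g,\tau) \le 2 \zeta \ \Longrightarrow \ g = F(\yy) \text{ for some } \yy \text{ within } \kappa'/2 \text{ of } \bar \yy \ .
\end{equation}
Fix a $\zeta$-guide $(\Psi_m)$ and let $D$ be given by Lemma \ref{lemspread}. Let $A \ge 1$ be a Lipschitz constant for $F$ on $\mathcal U$, and also for the right multiplication on $G$ by any element of $F(\mathcal U)$. Set
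$$ \eta := \frac{\min(\kappa',\zeta)}{7A^3} \ . $$
Finally, let $\mathcal O \subset S$ be a compact set containing all the coordinates of all the points of $\mathcal U$, and let $D_0 := \max_{y \in \mathcal O} d(o, y o)$. \\

Now let $R$, $H$ and $\chi$ be given. The proof has three steps. We build two finite alphabets in $H \cap S$, we write the itineraries of the lines in these alphabets, and we separate the lines by passing to a finite index subgroup.

\subsection{Proof of the encoding proposition: step 1}

Let $\mathsf n_\xi$ and $\bar{\mathsf n}_\xi$ be the horocyclic one-parameter subgroups of $S$, with
$$ a_{-t} \, \mathsf n_\xi \, a_t = \mathsf n_{e^t \xi} \ , \qquad a_{-t} \, \bar{\mathsf n}_\xi \, a_t = \bar{\mathsf n}_{e^{-t} \xi} \ . $$
We normalise them so that $\dist(1,\mathsf n_\xi) \le |\xi|$.

\begin{lemma}
\label{lemletters}
For every large enough $T$ there are two disjoint finite subsets $\mathcal A^-, \mathcal A^+$ of $H \cap S$, on whose union $\chi$ is a non-zero constant, such that the following holds.
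\begin{enumerate}
\item For each sign and all $x, y \in \mathcal O$, there are $\gamma \in \mathcal A^\pm$ and $|\xi| \le \eta$ such that $\dist(\gamma^{-1} x \, \mathsf n_\xi \, a_T \, , \, y) \le \eta$.
\item The set $\mathcal A^- \cup \mathcal A^+$ freely generates a group $\Sigma$. Map its Cayley tree to $Q$ by sending each vertex $w$ to $w o$ and each edge to a geodesic segment. Then disjoint subtrees have images at distance at least $T/2$.
\end{enumerate}
\end{lemma}

\textbf{Proof.} The group $\ker \chi \cap S$ is a non-trivial normal subgroup of a cocompact lattice of $S$, so its limit set is the whole circle $\partial Q$. For such a Fuchsian group the geodesic flow is topologically mixing, by a theorem of Hedlund \cite{He}; see also \cite{Da}. By (F2), we can fix $\gamma_0 \in H \cap S$ with $\chi(\gamma_0) \ne 0$. Let $\alpha, \beta \in S$. Applying mixing to neighbourhoods of $\alpha$ and $\gamma_0 \beta$, we find, for all large $T$, an element
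\begin{equation}
\label{eqletter}
\gamma = \alpha_T \, a_T \, \beta_T^{-1} \in H \cap S \quad \text{with} \quad \chi(\gamma) = \chi(\gamma_0) \ ,
\end{equation}
where $\alpha_T \to \alpha$ and $\beta_T \to \beta$ as $T \to \infty$. The points $\gamma o$ and $\gamma^{-1} o$ then converge to the forward endpoint of $\alpha$ and to the backward endpoint of $\beta$.

Let $\eta' > 0$ be small. For each sign, choose a finite set of pairs $(\alpha,\beta)$ which comes within $\eta'$ of every point of $\mathcal O \times \mathcal O$. By a small perturbation, we arrange that the forward endpoints of all the $\alpha$ and the backward endpoints of all the $\beta$, in both sets together, are pairwise distinct. Let $\mathcal A^\pm$ consist of the corresponding elements \eqref{eqletter}.

Given $x, y \in \mathcal O$ and $T$ large, choose $\gamma \in \mathcal A^\pm$ with $\alpha_T$ within $2\eta'$ of $x$ and $\beta_T$ within $2\eta'$ of $y$. We can write $\alpha_T^{-1} x = \bar{\mathsf n}_{\xi'} \, a_t \, \mathsf n_{-\xi}$ with $\xi, \xi', t = O(\eta')$. Then
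$$ \gamma^{-1} x \, \mathsf n_\xi \, a_T = \beta_T \, \bar{\mathsf n}_{e^{-T} \xi'} \, a_t \ . $$
This gives the first item if $\eta'$ is small enough.

Consider the Cayley tree of the abstract free group on $\mathcal A^- \cup \mathcal A^+$. The images of its edges have length $T + O(1)$. By our choice of endpoints, the angles at which they meet are bounded below as $T \to \infty$. A path joining two disjoint subtrees contains $j \ge 1$ full edges and has at most $j+1$ corners. By Lemma \ref{lembroken}, the endpoints of its image are at distance at least $j(T - O(1)) \ge T/2$. This proves the second item, including the freeness. \hfill $\blacksquare$ \\

We fix $T$ such that moreover $e^T \ge 2A$ and $T/2 > 2R + 2D_0$.

\subsection{Proof of the encoding proposition: step 2}

\begin{lemma}
\label{lemsteer}
There are sequences $y_k^\pm \in \mathcal O$ and $\gamma_k^\pm \in \mathcal A^\pm$, indexed by $k \in \ZZ$, such that
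\begin{equation}
\label{eqorbit}
y_{k+q}^\pm = (\gamma_k^\pm)^{-1} \, y_k^\pm \, a_T \ ,
\end{equation}
and a necklace with controls $u_k = (y_k^-)^{-1} y_k^+$ which is $D$-spread along $K$.
\end{lemma}

\textbf{Proof.} Write $\yy_m := (y_{mq+i}^-, y_{mq+i}^+)_{0 \le i < q}$ and $\varphi_m := \Phi_{mq}$. By Lemma \ref{lemspread}, it is enough to solve \eqref{eqorbit} together with
\begin{equation}
\label{eqgoal}
\yy_m \in \mathcal U \ , \qquad \varphi_{m+1} = \varphi_m F(\yy_m) \ , \qquad \dist(\varphi_m,\Psi_m) \le \kappa \ .
\end{equation}
These conditions are closed, and they confine each unknown to a compact set. By diagonal extraction, it is enough to solve them on an arbitrary finite range of values of $m$, starting at some $m_0$.

We set $\varphi_{m_0} := \Psi_{m_0}$ once and for all, and define the following $\varphi_m$ by the recursion in \eqref{eqgoal}. We create the $\yy_m$ one at a time. Each creation modifies the earlier ones slightly. We show by induction that, at the moment when $\yy_n$ is created,
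\begin{equation}
\label{eqcreation}
\yy_n \text{ is within } \kappa'/2 + \eta \text{ of } \bar \yy \quad \text{and} \quad \dist(\varphi_{n+1}, \Psi_{n+1}) \le 3A^2 \eta \ .
\end{equation}
For $n = m_0$, we use \eqref{eqopen} to solve $F(\yy_{m_0}) = \Psi_{m_0}^{-1} \Psi_{m_0+1}$.

Suppose that $\yy_n$ has just been created. The element $\Psi_{n+1}^{-1} \Psi_{n+2}$ is within $\zeta$ of $\tau$, so it belongs to $F(\mathcal U)$. Hence
$$ \dist(\varphi_{n+1}^{-1} \Psi_{n+2}, \tau) \le 3A^3 \eta + \zeta \le 2 \zeta \ . $$
By \eqref{eqopen}, there is $\yy^*$ within $\kappa'/2$ of $\bar \yy$ such that $\varphi_{n+1} F(\yy^*) = \Psi_{n+2}$.

We treat the $2q$ coordinates separately. Apply Lemma \ref{lemletters} (1), with the sign of the coordinate, to its value $x$ in $\yy_n$ and its value $y$ in $\yy^*$. We get a letter $\gamma$ and a number $\xi$. Define this coordinate of $\yy_{n+1}$ to be $\gamma^{-1} x \, \mathsf n_\xi \, a_T$. For each $m \le n$, multiply this coordinate of $\yy_m$ on the right by $\mathsf n_{e^{-T(n-m)} \xi}$. The relations \eqref{eqorbit} then hold up to $\yy_{n+1}$, and $\yy_{n+1}$ is within $\eta$ of $\yy^*$.

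In this operation $\yy_m$ moves by at most $\eta (2A)^{m-n}$. Over the whole process it therefore moves by at most $2\eta$ after its creation. Since $3\eta \le \kappa'/2$, it always stays in $\mathcal U$. Consequently, for $m \le n$, the operation moves $\varphi_{m+1}$ by at most
$$ \sum_{j \le m} A^{m-j} \cdot A \eta \, (2A)^{j-n} \le 2 A \eta \, (2A)^{m-n} \ . $$
In particular $\varphi_{n+1}$ moves by at most $2A\eta$. The new element $\varphi_{n+2}$ is thus within $2A^2 \eta + A \eta \le 3A^2 \eta$ of $\Psi_{n+2}$, which is \eqref{eqcreation} for $n+1$.

Finally, each $\varphi_m$ moves by at most $4A\eta$ in total after its creation. So it stays within $7A^2 \eta \le \kappa$ of $\Psi_m$. \hfill $\blacksquare$

\subsection{Proof of the encoding proposition: step 3}

Define $w_k^\pm \in \Sigma$ by $w_k^\pm := 1$ for $0 \le k < q$ and $w_{k+q}^\pm = w_k^\pm \gamma_k^\pm$ for all $k \in \ZZ$. Set
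$$ f_k^\pm := w_k^\pm \, y_k^\pm \ , \qquad b_k := w_k^- \, (w_k^+)^{-1} \ . $$
Property (E1) follows from \eqref{eqorbit}. We have
\begin{equation}
\label{eqheight}
\chi(w_k^\pm) = \lfloor k/q \rfloor \, \chi(\gamma_0) \ ,
\end{equation}
so $b_k \in \Sigma \cap \ker \chi$. The exponent sum of the letters of $\mathcal A^-$ in $b_k$ is $\lfloor k/q \rfloor$, which gives (E3).

It remains to choose $\Gamma_0$ and to check (E2). Let $\mathcal T \subset Q$ be the image of the Cayley tree of $\Sigma$, and write $\mathcal T = \Sigma \cdot \mathcal T_0$ with $\mathcal T_0$ compact. Only finitely many $h \in H$ satisfy $d(\mathcal T_0, h \mathcal T_0) \le 2R + 2D_0$. By Agol's theorem \cite[Theorem 9.2]{Ag2}, every finitely generated subgroup of the fundamental group of a closed hyperbolic $3$-manifold is an intersection of finite index subgroups. So there is a finite index subgroup $H' < H$ which contains $\Sigma$ and none of these finitely many elements outside $\Sigma$. Then
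\begin{equation}
\label{eqfar}
d(\mathcal T, h \mathcal T) > 2R + 2D_0 \quad \text{for all } h \in H' \setminus \Sigma \ .
\end{equation}
We set $\Gamma_0 := H' \cap \ker \chi$.

Fix $i$. For each sign, the vertices $w_k^\pm$ with $k \equiv i \bmod q$ form a bi-infinite path $\mathcal P^\pm$ in the Cayley tree. The line $f_i^\pm L$ passes through the points $f_k^\pm o$, which are within $D_0$ of the points $w_k^\pm o$. By convexity of the distance, this line lies within $D_0$ of the image of $\mathcal P^\pm$.

Suppose that a ball of radius $R$ meets several of the lines $b f_i^\pm L$. By \eqref{eqfar}, the corresponding elements $b$ lie in a single left coset of $\Sigma$. After a translation by $\Gamma_0$ we may assume that they lie in $\Sigma$. Since $T/2 > 2R + 2D_0$, Lemma \ref{lemletters} (2) shows that any two of the paths $b \mathcal P^\pm$ share a vertex. By \eqref{eqheight}, a common vertex has the same index $k$ on both paths. If the two paths have the same sign, the relation $b w_k^\pm = b' w_k^\pm$ gives $b = b'$. So there is at most one line of each sign. If there are two, then $b w_k^- = b' w_k^+$ for some $k \equiv i \bmod q$, that is, $b' = b b_k$. This is (E2). \hfill $\blacksquare$

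\appendix

\section{Folded fibre groups}

This appendix proves Proposition \ref{propfold}. The construction is the classical bending along a totally geodesic surface \cite{JM}. We give the details because we need the convexity of $Y$ and a constant $C_0$ which does not depend on $R$. \\

Let $c$ be the constant of Lemma \ref{lembroken} for $\theta = \pi/4$. Choose $R' > R + 4c$ so large that $2/(1 - c/R') \le 2 + \epsilon/2$.

Take an orientable closed hyperbolic $3$-manifold which contains an immersed closed totally geodesic surface, for instance a manifold cover of the right-angled dodecahedral orbifold. By \cite[Theorem 9.2]{Ag2}, we may assume after a finite cover that it fibres over the circle. Let $\Pi \subset \HH^3$ be a plane covering the surface, and let $H_\Pi$ be the group of deck transformations which preserve the oriented plane $\Pi$. By the separability of $H_\Pi$, as in the proof of \eqref{eqfar}, there is a finite index subgroup $H \supset H_\Pi$ of the deck group such that $d(\Pi, h\Pi) \ge R'$ for all $h \in H \setminus H_\Pi$.

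Let $\chi : H \to \ZZ$ be induced by the fibration. Its kernel is a closed surface group whose limit set is $\partial \HH^3$. It has critical exponent $2$ in $\HH^3$; see \cite{BJ} or \cite[Corollary 1.2]{Bo2}. A subgroup of this kernel either is free or has finite index. As $H_\Pi$ is a closed surface group whose limit set is a circle, $\chi$ is non-zero on $H_\Pi$. \\

The planes $h \Pi$ cut $\HH^3$ into chambers, which are arranged in a tree. Chamber by chamber, we define a map $\phi : \HH^3 \to \HH^4$ which is isometric on each chamber and folds along each plane $h\Pi$ with dihedral angle $\pi/4$, always towards the same side. It is $1$-Lipschitz, and it is equivariant for a representation of $H$ into the orientation preserving isometries of $\HH^4$. We place $\HH^4$ in $\HH^d$ so that $\phi(\Pi) = Q$ and the two chambers adjacent to $\Pi$ are sent into the faces of $W$. We extend the action to $\HH^d$, trivially on the orthogonal complement of $\HH^4$. The group $H_\Pi$ preserves the orientation of $Q$ and both faces of $W$, so it is sent into $S$. This gives (F2).

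The image of a segment $[x,y]$ is a broken geodesic with angles at least $\pi/4$. Its inner sides have length at least $R'$, and it has at most $1 + d(x,y)/R'$ corners. Lemma \ref{lembroken} gives
\begin{equation}
\label{eqqi}
d(\phi(x),\phi(y)) \ge \left( 1 - \frac{c}{R'} \right) d(x,y) - c \ .
\end{equation}
So $\phi$ is proper and the representation is discrete and faithful. Since $\phi$ is $1$-Lipschitz, the critical exponent of $\ker \chi$ in $\HH^d$ is at least $2$, which gives (F1). The map $\phi$ is also injective. Indeed, if $\phi(x) = \phi(y)$ then $d(x,y) < R'$, so $[x,y]$ crosses at most one fold, and then $x=y$.

The properly embedded hypersurface $\phi(\HH^3)$ separates $\HH^4$ into two components. Let $Y$ be the closure of the one towards which we folded. It is closed, connected and locally convex, hence convex, and it is $H$-invariant. It is contained in its tangent cone at a point of $Q$, which is $W$. By \eqref{eqqi}, points at distance at least $R'$ from $\Pi$ are sent at distance at least $R' - 2c > R$ from $Q$. So $\phi(\HH^3)$ coincides with the boundary of $W$ in the $R$-neighbourhood of $Q$, and (F3) follows.

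Finally, let $\mu$ be the image under $\phi$ of the volume of $\HH^3$. The preimage of $B(\phi(x),1)$ contains the unit ball about $x$, whose volume exceeds $1$. By \eqref{eqqi}, the preimage of $B(\phi(x),\rho)$ is contained in the ball of radius $(\rho + c)/(1 - c/R')$ about $x$. This gives (F4) with $C_0 = \frac{\pi}{2} \, e^{(2 + \epsilon/2)c}$. \hfill $\blacksquare$

\end{document}
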